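\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\newtheorem{prop}{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fS}{\mathfrak{S}}

\begin{document}
\title{Rises and Falls of Additive Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how often an additive arithmetic function increases from one integer to the next. For every real additive function $f$, the integers with $f(n+1)>f(n)$ have a natural density, and so do those with $f(n+1)<f(n)$. Both densities equal one half unless $f(p)=c\log p$ outside a set of primes with convergent reciprocal sum, and in that case they are given by an explicit formula. Nothing is assumed about the size or regularity of $f$. The main step is to show that any two additive functions whose values do not concentrate in bounded intervals are asymptotically independent at consecutive integers. It follows that the frequency of falls is comparable, with absolute constants, to the distance from $f$ to the nondecreasing multiples of the logarithm.
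\end{abstract}

\section{Introduction}

The comparison of arithmetic functions at consecutive integers goes back to a question of Chowla, who asked whether $n+1$ has more divisors than $n$ for half of all integers. Erdős (1936) proved that it does. He approached the problem through additive functions, treating the number of prime factors and the nonnegative functions for which $\sum_p f(p)/p$ converges. The same question can be asked of any real additive function. Do the integers with $f(n+1)>f(n)$ have a density, and when is it one half?

Classical probabilistic number theory gives the answer when $f$ is governed by the small primes. This covers differences that have a limit law without normalization, which were characterized by Hildebrand (1988), and the Gaussian cases of LeVeque (1949) and Kubilius (1964).\footnote{Elliott (1994) studies limit laws for sums of two shifted additive functions, under a restriction on the growth of the normalization.}

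The large primes are much harder. For the single function $f(n)=\sum_{p\mid n}2^p$, the question is whether the largest prime factor of $n+1$ exceeds that of $n$ half of the time, as conjectured by Erdős and Turán. Erdős and Pomerance (1978) obtained a positive proportion. Teräväinen (2018) obtained one half in logarithmic density, and Tao and Teräväinen (2019) at almost all scales. Natural density was reached by OpenAI (2026a), who showed that the sizes of the large prime factors of $n$ and $n+1$ are independent.

For arbitrary additive functions much less has been known. Erdős (1946) conjectured that $f$ is a multiple of the logarithm if its falls have density zero. After partial progress by Mangerel (2022), this was confirmed by a recent AI-assisted argument, described in Mangerel (2026). The latter paper also shows that the local maxima of a function whose values do not concentrate have positive upper logarithmic density. These results show that certain patterns are not negligible. To our knowledge, the existence of a frequency of rises for a general $f$ has remained open, even in logarithmic density.

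This paper answers the question for every real additive function, in natural density (Prop.~\ref{main}). The answer comes from an independence theorem for $f(n)$ and $g(n+1)$ that requires no normalization and no limit law (Prop.~\ref{indep}). The Erdős--Turán conjecture and the conjecture of Erdős (1946) both follow as special cases.

We work with the level sets $\{n:f(n)\le t\}$. A general $f$ may take huge values of both signs on the primes, on many different scales, so no single normalization captures it. However, membership in a level set is a monotone function of the large values, and this lets us approximate each level set by boundedly many multiplicative functions.\footnote{These functions change with the scale and are pretentious, so the two-point Elliott theorem of OpenAI (2026b) does not apply to them.} We then prove a decorrelation theorem for arbitrary sequences that are insensitive to multiplication by fixed integers. The architecture of that proof is due to OpenAI (2026a): a divisor weight built from fair splittings, a Cauchy--Schwarz step and change of variables that produce a graph, and a comparison with an independent model in cut norm. Our addition is to average the weight over many levels and use martingale orthogonality. This replaces their circle-method and Selberg--Delange estimates by the fundamental lemma of the sieve. We give the proof in full and assume no result of that paper.

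Section 2 contains the definitions and the results we quote. Sections 3 and 4 study level sets under multiplication and in short intervals. Section 5 proves independence, section 6 computes the frequencies of rises and falls, and section 7 gives two consequences. Section 8 concludes, and the decorrelation theorem is proved in the appendix.

\section{Setting and main definitions}

A function $f:\mathbb N\to\mathbb R$ is additive if $f(mn)=f(m)+f(n)$ for coprime $m,n$. We write $\Pp_x$ and $\E_x$ for probability and expectation when the integer variable is uniform on $[1,x]$. The density of a set is the limit of its $\Pp_x$-probability. The letter $p$ always denotes a prime.

\textbf{Dispersed function:} An additive function $f$ is dispersed if
\[
\sum_p\frac{\min\{1,(f(p)-c\log p)^2\}}{p}=\infty\qquad\text{for every real }c.
\]
These are the functions that are not finitely distributed in the sense of Erdős (1946).

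\textbf{Exceptional function:} An additive function $f$ is exceptional if, for some real $c$, the sum of $1/p$ over the primes with $f(p)\ne c\log p$ converges. The constant $c$ is then unique, and $f$ is not dispersed.

A \emph{family} is a collection of functions $F=F_x:\mathbb N\to\mathbb C$ with $|F|\le1$, where $x$ tends to infinity through some set of real numbers.

\textbf{Stable family:} A family $F$ is stable if $\E_{Cx}|F(an)-F(n)|\to0$ for every fixed integer $a\ge1$ and every fixed $C>0$.\footnote{This is a scale-dependent form of the stable sets studied in Hildebrand (1985).}

\textbf{Balanced family:} A family $G$ is balanced if, for every fixed integer $q\ge1$,
\[
\lim_{H\to\infty}\ \sup_{C\ge1}\ \limsup_{x\to\infty}\ \E_{Cx}\Big|\frac1H\sum_{1\le i\le H}G(n+qi)\Big|=0.
\]

We use the prime number theorem and the Turán--Kubilius inequality freely. We also need the following results. The first is Ruzsa's (1980) bound: uniformly in the real additive function $f$,
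\begin{equation}\label{ruzsa}
\sup_t\Pp_x(t\le f<t+1)\ll\Big(\min_\lambda\Big\{\lambda^2+\sum_{p\le x}\frac{\min\{1,(f(p)-\lambda\log p)^2\}}p\Big\}\Big)^{-1/2}.
\end{equation}

For multiplicative functions bounded by one, put
\[
\D(h,h';Y)^2=\sum_{p\le Y}\frac{1-\operatorname{Re}h(p)\overline{h'(p)}}p.
\]
This distance satisfies the triangle inequality. A standard consequence of the Vinogradov--Korobov bound is that
\begin{equation}\label{vk}
\D(\chi,n^{i\alpha};Y)\to\infty\qquad(Y\to\infty).
\end{equation}
This holds uniformly for $|\alpha|\le Y$ if $\chi$ is a fixed nonprincipal Dirichlet character, and uniformly for $\varepsilon\le|\alpha|\le Y$ if $\chi=1$ and $\varepsilon>0$ is fixed.

The last result is due to Matomäki and Radziwiłł (2020, Theorem 1.7 and Corollary 1.10). Let $h$ be multiplicative with $|h|\le1$, let $\alpha$ minimize $\D(h,n^{i\alpha};Y)$ over $|\alpha|\le Y$, and let $H\to\infty$ with $H\le\sqrt Y$. Then, uniformly in $h$, for all but $o(Y)$ integers $N\in[Y,2Y]$,
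\begin{equation}\label{mr}
\frac1H\sum_{N<n\le N+H}h(n)=\frac1H\int_N^{N+H}u^{i\alpha}\,du\cdot\frac1Y\sum_{Y<n\le2Y}h(n)n^{-i\alpha}+o(1).
\end{equation}
If the minimal distance tends to infinity, the main term may be omitted.

\section{Stability of level sets}

Multiplying $n$ by a fixed integer usually moves $f(n)$ by a bounded amount. When $f$ is dispersed, such a move rarely crosses a given threshold.

\begin{prop}\label{stable}
If $f$ is dispersed, then $\sup_t\Pp_x(|f-t|\le K)\to0$ for every fixed $K$. For any real numbers $t_x$, the family $\one[f\le t_x]$ is stable.
\end{prop}

\begin{proof}
If the first claim fails, the minimum in (\ref{ruzsa}) is bounded along a sequence of $x$. The minimizers $\lambda$ then have a limit point $c$, and Fatou's lemma shows that $f$ is not dispersed.

The difference $f(an)-f(n)$ depends only on the exponents in $n$ of the primes dividing $a$. For each $\varepsilon>0$ it is therefore bounded outside a set of upper density at most $\varepsilon$. Stability follows from the first claim at scale $Cx$.
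\end{proof}

Stability also makes averages insensitive to the scale. The argument is of the kind used by Hildebrand (1986) for multiplicative functions.

\begin{prop}\label{scale}
If $F$ is stable, then $\E_{Cx}F-\E_xF\to0$ for every fixed $C>0$.
\end{prop}

\begin{proof}
Every sequence of $x$ has a subsequence along which $\mu(u)=\lim\E_{e^ux}F$ exists for all real $u$, and $\mu$ is bounded and Lipschitz. We must show that $\mu$ is constant. Put $L=\sum_{p\le w}1/p$. The Turán--Kubilius inequality for $\sum_{p\le w}\one[p\mid n]$, together with stability, gives
\[
\mu(u)=\frac1L\sum_{p\le w}\frac{\mu(u-\log p)}p+O(L^{-1/2}).
\]
By the prime number theorem, the sum is $\int_1^{\log w}\mu(u-v)\,dv/v+o(L)$ as $w\to\infty$. A fixed change in $u$ changes this integral by a bounded amount. Letting $w\to\infty$ finishes the proof.
\end{proof}

\section{Level sets in short intervals}

We now express a level set through multiplicative functions. Rescaling $f$ by a factor that depends on $x$ is also the first step of the argument described in Mangerel (2026). Here the factor is adapted to the threshold, and the large values are kept rather than truncated.

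\begin{prop}\label{approx}
Let $f$ be dispersed, let $t=t_x$ be real, and let $0<\varepsilon<1$. There are finitely many families $h_l$ of multiplicative functions of modulus one, and coefficients $c_l$ bounded independently of $x$, such that
\[
\limsup_{x\to\infty}\E_x\Big|\one[f\le t]-\sum_lc_lh_l\Big|\ll\varepsilon.
\]
Moreover, $\D(h_l,1;x)$ is bounded and $h_l(p^k)\to1$ for each fixed prime power $p^k$.
\end{prop}

\begin{proof}
Let $\Delta$ be the least $u\ge0$ with $\Pp_x(|f-t|\le u)\ge\varepsilon$. Then $\Pp_x(|f-t|<\Delta)\le\varepsilon$, and $\Delta\to\infty$ by Prop.~\ref{stable}. Applying (\ref{ruzsa}) to $f/\Delta$ gives $\lambda=\lambda_x$ such that $g=f/\Delta-\lambda\log$ satisfies
\[
\lambda^2+\sum_{p\le x}\frac{\min\{1,g(p)^2\}}p\le L,
\]
where $L$ depends only on $\varepsilon$. Any limit point $\lambda_0$ of $\lambda$ satisfies $\sum_p\min\{1,\lambda_0^2\log^2p\}/p\le L$. Hence $\lambda\to0$, and $g(p^k)\to0$ for each fixed prime power.

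Let $\cQ=\{p\le x:|g(p)|>1\}$. Its reciprocal sum is at most $L$, and each fixed prime eventually lies outside it. Put
\[
g_1(n)=\sum_{p\mid n,\ p\le x,\ p\notin\cQ}g(p),\qquad g_2(n)=\sum_{p\mid n,\ p\in\cQ}g(p).
\]
The Turán--Kubilius inequality gives $m=m_x$ with $\E_x(g_1-m)^2\ll L$. Both $\log(x/n)$ and the squarefull part of $n$ are bounded in probability. So there is $t'=t'_x$ such that, in probability,
\[
(f-t)/\Delta=(g_1-m)+g_2-t'+o(1).
\]

Choose an integer $K=K(\varepsilon)$ such that, outside a set of probability $\varepsilon$, we have $|g_1-m|\le K-1$ and $n$ has fewer than $K$ prime factors in $\cQ$. For $u\in\frac12\mathbb Z\cap[-K,K)$, let $\phi_u$ be the tent function of height one and half-width $\frac12$ centered at $u$ on the circle $\mathbb R/2K\mathbb Z$. These functions sum to one. Outside a set of probability $O(\varepsilon)$ we also have $|f-t|\ge\Delta$, and therefore
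\begin{equation}\label{tent}
\one[f\le t]=\sum_u\phi_u(g_1-m)\,\one[g_2\le t'-u].
\end{equation}

Fix a small $\delta>0$. Order $\cQ$ by the value of $g(p)$, and cut it into $D\le L/\delta+1$ consecutive bins, each of reciprocal sum at most $2\delta$. For $1\le k<K$, a vector $\beta\in\{1,\dots,D\}^k$ defines a box of $k$-tuples of primes. Call the box \emph{ambiguous} for $u$ if $g(p_1)+\dots+g(p_k)\le t'-u$ holds for some of its tuples and fails for others.

If this inequality fails for a tuple in the box $\beta$, it fails throughout every box $\beta+(i,\dots,i)$ with $i\ge1$. Each diagonal thus contains at most one ambiguous box, so there are at most $kD^{k-1}$ of them. The probability that $n$ is divisible by $k$ distinct primes forming a tuple in a given box is at most $(2\delta)^k$. Summing over $u$ and $k$, ambiguous boxes have total probability $O_\varepsilon(\delta)$, which is less than $\varepsilon$ for a suitable $\delta$.

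Let $\omega_i(n)$ count the prime factors of $n$ in bin $i$. Outside a set of probability $O(\varepsilon)$, we may now replace $\one[g_2\le t'-u]$ in (\ref{tent}) by a $\{0,1\}$-valued function of $(\omega_1,\dots,\omega_D)$ modulo $K$. The resulting expression lies in $[0,1]$ for every $n$. Expand these functions in characters of $(\mathbb Z/K\mathbb Z)^D$, and approximate each $\phi_u$ within $\varepsilon/K$ by a trigonometric polynomial. We obtain a bounded combination of the multiplicative functions
\[
h=\exp\Big(2\pi\sqrt{-1}\,\Big(\frac{\ell g_1}{2K}+\sum_{i\le D}\frac{\ell_i\omega_i}K\Big)\Big),
\]
with bounded integers $\ell,\ell_i$. They satisfy $\D(h,1;x)^2\ll(1+\ell^2)L$ and $h(p^k)=h(p)\to1$.
\end{proof}

It follows that a dispersed function has the same distribution in almost all short progressions as it has globally.

\begin{prop}\label{balanced}
If $f$ is dispersed and the $t_x$ are real, then the family $\one[f\le t_x]-\Pp_x(f\le t_x)$ is balanced.
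\end{prop}

\begin{proof}
By Props.~\ref{stable} and \ref{scale}, at scale $Cx$ we may replace $\Pp_x(f\le t_x)$ by $\Pp_{Cx}(f\le t_x)$. So it is enough to prove that
\[
\lim_{H\to\infty}\limsup_{x\to\infty}\ \sup_t\ \E_x\Big|\frac1H\sum_{i\le H}\one[f(n+qi)\le t]-\Pp_x(f\le t)\Big|=0,
\]
where $x$ now runs through all real numbers. A failure would occur along a sequence of triples $(x,t,H)$ with $H\to\infty$ and $H\le\log x$. By Prop.~\ref{approx}, it suffices to show along such a sequence that
\[
\E_x\Big|\frac1H\sum_{i\le H}h(n+qi)-\mu\Big|\to0,\qquad\mu=\E_xh,
\]
for each family $h=h_l$. This family is stable because $h(p^k)\to1$.

The indicator of a class modulo $q$ is a linear combination of functions $\one[d\mid n]\chi(n/d)$, where $d\mid q$ and $\chi$ is a primitive character, possibly $\chi=1$. By stability we may replace $h(n)$ by $h(n/d)$. It remains to show that $(h-\mu)\chi$ has average $o(1)$ on almost all intervals of length $qH/d$ in $[Y,2Y]$, whenever $Y\le x$ is a fixed multiple of $x$.

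The distance $\D(h\chi,\chi;Y)$ is bounded. If $\chi\ne1$, then (\ref{vk}) and (\ref{mr}) deal with $h\chi$, and the short averages of $\mu\chi$ tend to zero by periodicity. If $\chi=1$, then (\ref{vk}) forces $\alpha\to0$ in (\ref{mr}). The main term is then the mean of $h$ over $(Y,2Y]$ up to $o(1)$, and this is $\mu+o(1)$ by Prop.~\ref{scale}.
\end{proof}

\section{Independence at consecutive integers}

Stability and balance are the only properties of level sets that we need.

\begin{prop}\label{decor}
Let $F$ and $G$ be real stable families, and suppose that $G$ is balanced. Then $\E_xF(n)G(n+1)\to0$.
\end{prop}

\begin{proof}
See the appendix.
\end{proof}

\begin{prop}\label{indep}
If $f$ and $g$ are dispersed, then as $x\to\infty$,
\[
\sup_{s,t}\big|\Pp_x\big(f(n)\le s,\ g(n+1)\le t\big)-\Pp_x(f\le s)\,\Pp_x(g\le t)\big|\to0.
\]
Moreover, if $n'$ is an independent copy of $n$, then
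\[
\sup_t\big|\Pp_x\big(f(n)+g(n+1)\le t\big)-\Pp\big(f(n)+g(n')\le t\big)\big|\to0.
\]
\end{prop}

\begin{proof}
For arbitrary $s_x,t_x$, take $F=\one[f\le s_x]$ and $G=\one[g\le t_x]-\Pp_x(g\le t_x)$. Props.~\ref{stable}, \ref{balanced} and \ref{decor} give the first claim.

Fix $k$. The largest atoms of $f$ and $g$ tend to zero, so for each function we can cut the line into $k$ intervals of probability $1/k+o(1)$. Each of the resulting $k^2$ cells has probability $k^{-2}+o(1)$, both for $(f(n),g(n+1))$ and for $(f(n),g(n'))$. A half-plane $u+v\le t$ splits at most $2k$ cells. Letting $k\to\infty$ gives the second claim.
\end{proof}

As an illustration, let $S$ be any set of primes with divergent reciprocal sum, and take $f(n)=g(n)=\sum_{p\mid n,\,p\in S}2^p$. The largest prime factors of $n$ and $n+1$ that belong to $S$ are then asymptotically independent. When $S$ contains all primes, this is the joint Dickman law of OpenAI (2026a). More generally, the second claim reduces the limit theory of $f(n)+g(n+1)$, under any normalization, to that of a sum of two independent variables.

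\section{Frequencies of rises and falls}

To describe the exceptional case, write $f=c\log+f_0$. Let $Z_p$ be independent random variables. For each $k\ge1$, $Z_p$ takes each of the values $f_0(p^k)$ and $-f_0(p^k)$ with probability $(1-1/p)p^{-k}$, and it is zero with the remaining probability $1-2/p$. Probabilities of coinciding values are added. When $f$ is exceptional with constant $c$, almost surely only finitely many $Z_p$ are nonzero, and we put
\[
\theta=\Pp\Big(\sum_pZ_p=0\Big).
\]

\begin{prop}\label{main}
For every real additive function $f$, the sets on which $f(n+1)-f(n)$ is positive, zero and negative have natural densities $d_+$, $d_0$ and $d_-$. If $f$ is not exceptional, then
\[
d_+=d_-=\tfrac12,\qquad d_0=0.
\]
If $f$ is exceptional with constant $c$, then
\[
d_+=\frac{1-\theta}2+\theta\,\one[c>0],\qquad d_0=\theta\,\one[c=0],\qquad d_-=\frac{1-\theta}2+\theta\,\one[c<0].
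\]
\end{prop}

\begin{proof}
Suppose first that $f$ is dispersed. The variable $f(n)-f(n')$ is symmetric, and by Prop.~\ref{stable} it lies in $[-K,K]$ with probability $o(1)$. Prop.~\ref{indep} with $g=-f$ therefore gives, for each fixed $K\ge0$,
\begin{equation}\label{gap}
\Pp_x\big(f(n+1)>f(n)+K\big)\to\tfrac12,\qquad\Pp_x\big(f(n+1)<f(n)-K\big)\to\tfrac12.
\end{equation}

The remaining case is classical, and we include the argument. Now $f=c\log+f_0$ with $\sum_p\min\{1,f_0(p)^2\}/p<\infty$, so $Z=\sum_pZ_p$ converges almost surely by the three-series theorem. Let $f_w(n)$ be the sum of $f_0(p^k)$ over $p^k\,\|\,n$ with $p\le w$. By the Chinese remainder theorem, the law of $f_w(n+1)-f_w(n)$ converges in total variation to that of $\sum_{p\le w}Z_p$.

Consider the $n$ for which some $p>w$ divides $n(n+1)$ and satisfies either $|f_0(p)|>1$ or $p^2\mid n(n+1)$. Their upper density tends to zero as $w\to\infty$. By the Turán--Kubilius inequality, the other primes $p>w$ contribute to $f_0(n+1)-f_0(n)$ a term whose mean square is $\ll\sum_{p>w}\min\{1,f_0(p)^2\}/p$. Hence $f(n+1)-f(n)$ converges in law to the symmetric variable $Z$.

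By Lévy's theorem (Elliott 1979, Chapter 1), a convergent sum of independent discrete variables has no atom if the product of their largest atoms is zero. This is the case when $f$ is not exceptional, and then $d_+=d_-=\frac12$.

If $f$ is exceptional, then $f_0=f_w$ outside a set whose upper density tends to zero as $w\to\infty$. So the law of $f_0(n+1)-f_0(n)$ converges in total variation to that of $Z$. The term $c\log(1+1/n)$ tends to zero, so in the limit it affects the sign only when this difference vanishes. This gives the stated formulas.
\end{proof}

For example, take $f(n)=\log n+\one[p\mid n]$ for a fixed prime $p$. Then $\theta=1-2/p$, and the falls have density $1/p$.

\section{Near monotonicity and local extrema}

The last example shows that falls can be rare. They are rare only when $f$ agrees with a nondecreasing logarithm on most prime powers. Define
\[
\sigma(f)=\min\Big\{1,\ \inf_{c\ge0}\ \sum_{p^k:\ f(p^k)\ne c\log p^k}\frac1{p^k}\Big\}.
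\]

\begin{prop}
For every real additive function, $\sigma(f)/32\le d_-\le\sigma(f)$. In particular, if the falls have lower density zero, then $f=c\log$ with $c\ge0$.
\end{prop}

\begin{proof}
Unless $f$ is exceptional with $c\ge0$, we have $\sigma(f)=1$ and $d_-\ge\frac12$. In the remaining case only that $c$ gives a finite sum, and $d_-=\frac12\Pp(Z\ne0)$. The number $\pi_p=\Pp(Z_p\ne0)$ lies between $\sum_{k:f_0(p^k)\ne0}p^{-k}$ and twice this sum. This gives the upper bound.

For a set $S$ of primes put $Z_S=\sum_{p\in S}Z_p$. Changing the sign of $Z_S$ preserves the law of $Z$, so $\Pp(Z\ne0)\ge\frac12\Pp(Z_S\ne0)$. If some $\pi_p\ge\frac14$, take $S=\{p\}$. Otherwise choose $S$ with $\sigma(f)/4\le\sum_{p\in S}\pi_p\le\frac12$. Exactly one $Z_p$ with $p\in S$ is then nonzero with probability at least $\sigma(f)/8$. In both cases $\Pp(Z\ne0)\ge\sigma(f)/16$.
\end{proof}

Independence of pairs also gives information about triples. For dispersed functions, it replaces the positive upper logarithmic density of Mangerel (2026) by an explicit lower natural density.

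\begin{prop}
If $f$ is dispersed and $K\ge0$ is fixed, the integers with $f(n)>\max\{f(n-1),f(n+1)\}+K$ have lower density at least $\frac14$. The same holds for the corresponding local minima.
\end{prop}

\begin{proof}
By (\ref{gap}) we may take $K=0$. Use the $k$ intervals from the proof of Prop.~\ref{indep}. The probability that $f(n)$ lies in the $i$-th interval and both neighbors lie in lower ones is at least $1/k-2(k-i+1)/k^2-o(1)$. Sum the positive parts and let $k\to\infty$ to get $\int_{1/2}^1(2u-1)\,du=\frac14$. For minima, apply this to $-f$.
\end{proof}

\section{Conclusions}

Every additive function rises and falls with definite frequencies. These can differ from one half only when the function agrees with a multiple of the logarithm outside a thin set of primes. The size of the function plays no role, because the proof passes through its level sets.

Our argument gives no rate of convergence, and it concerns only pairs of integers. One expects each of the six orderings of a dispersed function at three consecutive integers to have density $\frac16$. This would replace the bound $\frac14$ for local maxima by the exact value $\frac13$, and it is not proved here.

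\section{References}

Alon, N., Fernandez de la Vega, W., Kannan, R., \& Karpinski, M. (2003). Random sampling and approximation of MAX-CSPs. Journal of Computer and System Sciences, 67, 212--243.

Elliott, P. D. T. A. (1979). Probabilistic Number Theory I. Springer.

Elliott, P. D. T. A. (1994). On the correlation of multiplicative and the sum of additive arithmetic functions. Memoirs of the AMS, 112(538).

Erdős, P. (1936). On a problem of Chowla and some related problems. Proceedings of the Cambridge Philosophical Society, 32, 530--540.

Erdős, P. (1946). On the distribution function of additive functions. Annals of Mathematics, 47, 1--20.

Erdős, P., \& Pomerance, C. (1978). On the largest prime factors of $n$ and $n+1$. Aequationes Mathematicae, 17, 311--321.

Hildebrand, A. (1985). On a conjecture of Balog. Proceedings of the AMS, 95, 517--523.

Hildebrand, A. (1986). On Wirsing's mean value theorem for multiplicative functions. Bulletin of the London Mathematical Society, 18, 147--152.

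Hildebrand, A. (1988). An Erdős--Wintner theorem for differences of additive functions. Transactions of the AMS, 310, 257--276.

Iwaniec, H., \& Kowalski, E. (2004). Analytic Number Theory. AMS.

Kubilius, J. (1964). Probabilistic Methods in the Theory of Numbers. AMS.

Ledoux, M., \& Talagrand, M. (1991). Probability in Banach Spaces. Springer.

LeVeque, W. J. (1949). On the size of certain number-theoretic functions. Transactions of the AMS, 66, 440--463.

Maier, H., \& Tenenbaum, G. (1984). On the set of divisors of an integer. Inventiones Mathematicae, 76, 121--128.

Mangerel, A. P. (2022). Additive functions in short intervals, gaps and a conjecture of Erdős. Ramanujan Journal, 59, 1023--1090.

Mangerel, A. P. (2026). On Sárközy's local extrema conjectures. arXiv:2610.08424.

Matomäki, K., \& Radziwiłł, M. (2020). Multiplicative functions in short intervals II. arXiv:2007.04290.

OpenAI (2026a). The joint Dickman law for consecutive integers. Preprint, github.com/openai/math.

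OpenAI (2026b). Ordinary two-point correlations of multiplicative functions. Preprint, github.com/openai/math.

Rudelson, M., \& Vershynin, R. (2007). Sampling from large matrices: an approach through geometric functional analysis. Journal of the ACM, 54(4).

Tao, T., \& Teräväinen, J. (2019). The structure of correlations of multiplicative functions at almost all scales, with applications to the Chowla and Elliott conjectures. Algebra \& Number Theory, 13, 2103--2150.

Teräväinen, J. (2018). On binary correlations of multiplicative functions. Forum of Mathematics, Sigma, 6, e10.

\section{Appendix}

\subsection{Notation}

Fix a large integer $M$ and put $\eta=1/M$. Let $R$ be an integer that is large in terms of $M$, and let $B$ be large in terms of both. The scale $x$ is chosen last. Implied constants are absolute, $C_M$ denotes quantities depending only on $M$, and $o(1)$ refers to $B\to\infty$. Put
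\[
J=\lceil e^{(\log B)^2}\rceil,\quad T=MJ,\quad y=e^{(\log B)^3},\quad z_r=e^{(3M)^rB}\quad(1\le r\le R+1),
\]
and let $\cP$ be the set of primes in $(y,z_{R+1}]$.

The following objects depend on a \emph{level} $r\le R$, which we usually suppress. Write $z=z_r$. Let $\cA$ be the set of powers of two in $[z^M,z^{2M}]$, and let $I(Y)=(Y,(1+\eta)Y]$. Put
\[
\nu(n)=2^{-\#\{p\mid n\,:\ y<p\le z\}}.
\]
Let $w(n)=\nu(n)$ if $n$ has no prime factor $\le y$, and $w(n)=0$ otherwise. With $V_0=\prod_{p\le y}(1-\frac1p)$ and $V=\prod_{y<p\le z}(1-\frac1{2p})$, we have
\[
|\cA|\asymp M\log z,\quad V_0=B^{o(1)},\quad V=B^{-\frac12+o(1)},\quad V_0V^2\sim\prod_{p\le z}\Big(1-\frac1p\Big)\asymp\frac1{\log z}.
\]

We use one sieve estimate. For each $p\le z$, let $u_p:\mathbb Z/p\mathbb Z\to[0,1]$ have mean $\bar u_p$ and equal one outside at most two classes. Then, for any interval $I$,
\begin{equation}\label{sieve}
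\sum_{n\in I}\prod_{p\le z}u_p(n)=(1+O(\eta))\,|I|\prod_{p\le z}\bar u_p+O(z^{M/5}).
\end{equation}
For indicator functions this is the fundamental lemma at level $z^{M/10}$ (Iwaniec and Kowalski 2004, Lemma 6.3). The general case follows by writing each $u_p$ as an average of indicators. The last error term is negligible in all our applications. In particular,
\begin{equation}\label{meanw}
\sum_{a\in I(Y)}w(a)=(1+O(\eta))\,\eta YV_0V\qquad(Y\ge z^M/T).
\end{equation}
An integer below $z^{3M}$ has at most $B^{1+o(1)}$ prime factors. Those exceeding $y$ therefore change our sieve products only by a factor $1+o(1)$.

We also need the twin-prime singular series
\[
\fS(j)=\prod_{p\mid j}\frac p{p-1}\prod_{p\nmid j}\Big(1-\frac1{(p-1)^2}\Big).
\]
It vanishes for odd $j$ and exceeds one for even $j$. It has an expansion $\fS(j)=\sum_{d\mid j}\gamma_d$ with $\gamma_d\ge0$ and $\sum\gamma_d/d<\infty$. Hence $\sum_{j\le Y}\fS(j)\ll Y$.

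Let $N$ be a Haar-random profinite integer, so that expectations of periodic functions of $N$ are their mean values. Let $s(n)$ be the part of $n$ composed of primes in $\cP$. Call a random integer $s$ \emph{harmonic} if it has the law of $s(N)$. If $d$ is composed of primes in $\cP$, then $\Pp(d\mid s)=1/d$, and given this event $s/d$ is harmonic. Also $\E\nu(s)=V$ and $\E\tau(s)^4\le B^{O(1)}$, where $\tau$ is the divisor function.

At each $p\in\cP$, the joint law of the exponents in $N+1,\dots,N+T$ is within $O(T^2/p^2)$ of the product law in total variation. Thus $s(N+1),\dots,s(N+T)$ can be coupled with independent harmonic variables, with failure probability $O(T^2/y)$.

Let $s,s'$ be independent and harmonic. Write $s_0$ and $s_1$ for the parts of $s$ composed of primes in $(y,z]$ and $(z,z^{3M}]$, and likewise for $s'$. Then $\E\tau(s_1)^2\le C_M$. Let $\cF_r$ be the $\sigma$-field generated by the exponents in $s,s'$ of the primes up to $z_r$. Let $\cG\in\cF_r$ be the event that $s_0s_0'$ is squarefree and at most $z^{M/10}$. Since $\E\log s_0\ll\log z$, we have $\Pp(\cG)=1-O(\eta)$.

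\subsection{A divisor weight that is close to one}

Define
\[
D_Y(n)=\frac1{\eta V_0V^2}\sum_{a\mid n,\ a\in I(Y)}w(a)\nu(n/a),\qquad W_r(n,n')=\frac1{|\cA|}\sum_{A\in\cA}D_A(n)D_{A/T}(n').
\]
This weight counts pairs of divisors with ratio close to $T$. The truncation in the next proof is in the spirit of Maier and Tenenbaum (1984).

\begin{prop}\label{weight}
We have $\E W_r(N,N+1)\ll1$ for each $r$, and
\[
\E\Big|\frac1R\sum_{r\le R}W_r(N,N+1)-1\Big|\ll\eta.
\]
\end{prop}

\begin{proof}
The weight depends only on $s(n),s(n')$ and is at most $B^{O(1)}\tau(s(n))\tau(s(n'))$. By the coupling and Cauchy--Schwarz, we may work with $W_r=W_r(s,s')$. By (\ref{meanw}), $\E W_r=1+O(\eta)$.

On $\cG$, write a divisor as $a=a_0a_1$ with $a_0\mid s_0$ and $a_1\mid s_1$. Then $w(a)\nu(s/a)=1/\tau(s_0)$. By (\ref{sieve}), the sum of $1/a_1$ over the $a_1\in I(Y/a_0)$ with no prime factor $\le z$ is $(1+O(\eta))\eta V_0V^2$. Hence
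\begin{equation}\label{condW}
\E[W_r\mid\cF_r]=1+O(\eta)\quad\text{on }\cG.
\end{equation}

Let $k_0$ be the largest integer with $z^{e^{-k_0}}\ge y$. For $0\le k\le k_0$, let $\omega_k$ count the primes in $(z^{e^{-k}},z]$ that divide $ss'$. It is a sum of independent indicators with mean $2k+O(1)$. By Chernoff's bound, there is $L=L(M)$ such that
\[
\cG'=\cG\cap\{\omega_k\ge\tfrac32k-L\text{ for all }k\le k_0\}
\]
has probability $1-O(\eta)$. Put $W_r'=W_r\one_{\cG'}$. By (\ref{condW}), both $\E(W_r-W_r')$ and $\E|\E[W_r'\mid\cF_r]-1|$ are $O(\eta)$. The variables $W_r'-\E[W_r'\mid\cF_r]$ are $\cF_{r+1}$-measurable, and hence orthogonal. As $R$ is large, it remains to show that $\E W_r'^2\le C_M$.

Let $a_0,c_0$ be uniformly random divisors of $s_0,s_0'$. Let $\Phi(a_1,c_1)$ be the probability, given $\cF_r$, that $|\log(a_0a_1/(Tc_0c_1))|\le\frac12$. On $\cG$,
\[
W_r\le C_M\log z\sum_{a_1\mid s_1,\ c_1\mid s_1'}\Phi(a_1,c_1),
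\]
where $a_1,c_1$ are restricted to $[z^{M/2},z^{3M}]$. For such $a_1$ we have $\E[\tau(s_1)\one[a_1\mid s_1]]\le C_M/a_1$. So Cauchy--Schwarz gives, on $\cG$,
\[
\E[W_r^2\mid\cF_r]\le C_M(\log z)^2\sum_{a_1,c_1}\frac{\Phi(a_1,c_1)^2}{a_1c_1},
\]
with $a_1,c_1$ free of primes $\le z$.

Expand the square using a second pair $(a_0',c_0')$. A contribution requires $|S|\le1$, where $S=\log(a_0c_0'/(a_0'c_0))$. For each $c_1$, the sum of $1/a_1$ is $O(1/\log z)$ by (\ref{sieve}), and $\sum1/c_1\le C_M$. Therefore
\[
\E W_r'^2\le C_M\log z\cdot\Pp(\cG',\ |S|\le1).
\]
On $\cG$ we may represent $S$ as $\sum_{y<p\le z}\xi_p\log p$ with $\xi_p=\zeta_p\one[p\mid ss']$. Here the $\zeta_p$ are new independent variables, equal to $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$. Let $S_k$ be the part of this sum with $p\le z^{e^{-k}}$.

Decompose according to the largest $k\le k_0$ such that $\xi_p=0$ for all $p>z^{e^{-k}}$. The event that these $\xi_p$ vanish and $\omega_k\ge\frac32k-L$ has probability at most $2^{L-3k/2}$, and it is independent of the smaller primes. If $k<k_0$, some $p\in(z^{e^{-k-1}},z^{e^{-k}}]$ has $\xi_p\ne0$. Since $\Pp(\xi_p\ne0)\le1/p$, setting $\xi_p$ to zero shows that
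\[
\Pp(\xi_p\ne0,\ |S_k|\le1)\le\frac2p\,\Pp\big(\big||S_k|-\log p\big|\le1\big).
\]
By Chebyshev's bound, the sum of the right side over these $p$ is $O(e^k/\log z)$. Consequently
\[
\Pp(\cG',\ |S|\le1)\le C_M\Big(2^{-3k_0/2}+\frac1{\log z}\sum_{k\ge0}\big(e\,2^{-3/2}\big)^k\Big)\le\frac{C_M}{\log z},
\]
because $2^{3/2}>e$ and $e^{k_0}=(\log z)^{1-o(1)}$.
\end{proof}

\subsection{Proof of Proposition \ref{decor}}

For $\sqrt J<j<J$, call $(a,b,c)$ a \emph{$j$-triple} at level $r$ if, for some $A\in\cA$,
\[
a,b\in I(A),\quad c\in I(A/T),\quad a-b=jc,\quad(a,c)=1,\quad w(a)w(b)w(c)>0.
\]
Since $j<y$, the three numbers are pairwise coprime. Put $\Lambda=(|\cA|\eta^3V_0^3V^6)^{-1}=B^{2+o(1)}$ and
\[
K_j^r(n)=\Lambda\sum_{\substack{j\text{-triples}\\ b\mid n,\ a\mid n+j}}w(a)w(b)w(c)\,\nu\Big(\frac nb\Big)\nu\Big(\frac{n+j}a\Big)\nu\Big(\frac{cn-b}{ab}\Big).
\]
Let $K_j=\frac1R\sum_rK_j^r$ and $\kappa_j=\fS(j)(1-j/J)/J$. Set $K_j=\kappa_j=0$ for all other integers $j$. For a matrix $D$, let $\|D\|$ be the maximum of $\sum u_iD_{ik}v_k$ over $u_i,v_k\in[-1,1]$.

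\begin{prop}\label{matrix}
We have $\E\big\|\big(K_{k-i}(N+i)-\kappa_{k-i}\big)_{i,k\le T}\big\|\ll\eta T$.
\end{prop}

This is proved in the next subsection. Taking $u_i=v_k=1$ shows in particular that $\sum_j\E K_j(N)\ll1$.

\begin{proof}[Proof of Proposition \ref{decor}]
Let $x$ be large in terms of $B$. All our weights are periodic and involve finitely many multipliers, so stability can be applied to each multiplier. By Prop.~\ref{weight},
\[
\E_xF(n)G(n+1)=\frac1R\sum_r\Sigma_r+O(\eta),\qquad\Sigma_r=\E_xF(n)G(n+1)W_r(n,n+1).
\]
Write $n=am$ and $n+1=cl_a$. Replace $F(n)$ by $F(m)$ and $G(n+1)$ by $G(l_a)$. Extending the range $m\le x/a$ to $m\le x/A$ adds only terms with $x<n\le(1+\eta)x$, of total weight $O(\eta)$. So, up to $O(\eta)$, the quantity $\Sigma_r$ equals
\[
\frac1{|\cA|\eta^2V_0^2V^4x}\sum_{A}\sum_{c\in I(A/T)}\sum_{m\le x/A}w(c)\nu(m)F(m)\sum_{\substack{a\in I(A)\\ c\mid am+1}}w(a)\nu(l_a)G(l_a).
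\]
Since $\sum_{A,c,m}w(c)\nu(m)\ll|\cA|\eta V_0V^2x/T$, Cauchy--Schwarz gives $\Sigma_r^2\ll\eta^2+Q_r$, where
\[
Q_r=\frac\Lambda{Tx}\sum_{A,c,m}w(c)\nu(m)\Big(\sum_aw(a)\nu(l_a)G(l_a)\Big)^2.
\]

Expand the square with indices $a,b$. Then $(a,c)=1$ and $a-b=jc$ with $|j|<J$. Each $j$ contributes trivially $O(\Lambda|\cA|/T)$, so the terms with $|j|\le\sqrt J$ contribute $o(1)$. By symmetry, the others give twice the contribution of $j>\sqrt J$.

For a $j$-triple, put $n'=bl_a$. Then
\[
n'+j=al_b,\qquad m=\frac{cn'-b}{ab}.
\]
As $m$ runs through its class modulo $c$, the integer $n'$ runs through the class modulo $ab$ defined by $b\mid n'$ and $a\mid n'+j$. Its range ends at $(1+O(\eta))Tx$. By stability, $G(l_a)G(l_b)$ may be replaced by $G(n')G(n'+j)$. Hence
\[
\frac1R\sum_rQ_r=2\sum_j\E_{Tx}K_j(n)G(n)G(n+j)+O(\eta).
\]

Apply Prop.~\ref{matrix} with $u_i=v_i=G(n+i)$ and average over $n\le Tx$. Each difference $j<J$ occurs $T-j=(1+O(\eta))T$ times. We may therefore replace $K_j(n)$ by $\kappa_j$ at a cost $O(\eta)$.

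Finally, expanding $\fS$ shows that, up to $o(1)$,
\[
\sum_j\kappa_jG(n+j)=\sum_d\gamma_d\int_0^1\frac1J\sum_{i\le uJ/d}G(n+di)\,du.
\]
The term of index $d$ is at most $\gamma_d/d$ in absolute value. For fixed $d$, balance with $C=T$ shows that its mean absolute value tends to zero when $x\to\infty$ and then $B\to\infty$. We conclude that $\limsup_x|\E_xF(n)G(n+1)|^2\ll\eta$, and $\eta$ is arbitrarily small.
\end{proof}

\subsection{Proof of Proposition \ref{matrix}}

\begin{proof}
\emph{Step 1: an independent model.} An \emph{edge} $e$ consists of two vertices $i<k\le T$ and a $(k-i)$-triple $(a,b,c)$ at some level. The triple determines the level. The edge is \emph{present} if $b\mid N+i$ and $a\mid N+k$. Put
\[
\rho_e=\frac bc-i,\qquad m_e=\frac{c(N+i)-b}{ab},\qquad d_e(v)=c(\rho_e+v)\quad(1\le v\le T).
\]
The rational number $\rho_e$ has denominator $c>1$. So $d_e(v)=c(N+v)-abm_e$ is a nonzero integer, with $d_e(i)=b$ and $d_e(k)=a$.

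The matrix is determined by the numbers $s(N+i)$ and by $\nu(m_e)$ for the present edges. We claim that, with failure probability $O(y^{-1/6})$, these can be coupled with $X_i$ and $\nu(X_e)$, where all the $X_i$ and $X_e$ are independent and harmonic.

Let $n_0$ be the sum of $T$, the number of present edges, and the number of primes of $\cP$ dividing some $N+v$. Then $\E n_0\le T^{O(1)}$, so we may assume $n_0\le y^{1/5}$. We discard two more events.

The first is that some $p\in\cP$ divides both $m_e$, for a present edge, and some $N+v$. Such a $p$ divides $d_e(v)$, which leaves at most $B^{1+o(1)}$ possibilities. Given that $e$ is present, $m_e$ is uniform on a reduced class modulo $c$, so $p\mid m_e$ has probability at most $1/p$. This event thus has probability at most $T^{O(1)}/y$.

The second is that two present edges have the same $\rho_e$. They then have the same $c$ and cover at least three vertices $v$. At these vertices $d_e(v)\mid N+v$, and the three divisors are pairwise coprime and lie in $[c,2Tc]$. Given $c$ and the vertices, one divisor determines the others. This event therefore has probability $\ll\sum_{c>y}T^4c^{-2}\ll T^4/y$.

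Now condition on all the $s(N+v)$. The residues of $N$ at different primes remain independent. If $p$ divides no $N+v$, the residue is uniform on $p-T$ classes. Call $p\in\cP$ \emph{regular} if it divides no $N+v$ and no $c$ of a present edge, and if the $\rho_e$ of the present edges and $-1,\dots,-T$ are distinct modulo $p$.

For regular $p$, the events $p\mid m_e$ are the disjoint events $N\equiv\rho_e\pmod p$. Their joint law is within $O(n_0^2/p^2)$ of that of independent events of probability $1/p$. There are at most $n_0^2B^{1+o(1)}$ irregular primes. Apart from the first discarded event, the probability that one of them divides some $m_e$, or some $X_e$ with $e$ present, is at most $n_0^3B^{1+o(1)}/y$. Together with the coupling of the vertices, this proves the claim.

In both models the sum of the entries has second moment at most $T^{O(1)}$. By Cauchy--Schwarz, it therefore suffices to bound $\E\|D\|$, where $D_{ik}=K^*_{ik}-\kappa_{k-i}$ and $K^*_{ik}$ is the average over $r$ of
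\begin{equation}\label{model}
\Lambda\sum_{\substack{(k-i)\text{-triples}\\ b\mid X_i,\ a\mid X_k}}w(a)w(b)w(c)\,\nu(X_i/b)\,\nu(X_k/a)\,\nu(X_e).
\end{equation}
There are no triples when $j=k-i$ is odd, so from now on $j$ is even and $\sqrt J<j<J$.

\emph{Step 2: the entries are small.} We show that, for some absolute $q\in(1,2)$,
\begin{equation}\label{small}
\sum_{i,k}\E|D_{ik}|^q=o(T).
\end{equation}
Since $\sum_j\kappa_j^q=o(1)$, by convexity it suffices to treat (\ref{model}) at a single level. If it has $\ell$ terms, its $q$-th power is at most the sum of the $q$-th powers of the terms plus $2\Lambda^2\ell(\ell-1)$.

Consider two different $j$-triples. Write $a=d\alpha$, $a'=d\alpha'$, $b=d'\beta$ and $b'=d'\beta'$, with $(\alpha,\alpha')=(\beta,\beta')=1$. Both triples are present with probability $1/(d\alpha\alpha'd'\beta\beta')$. All six variables are coprime to $j$, each is either $1$ or in $(y,z^{3M}]$, and
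\[
d\alpha\equiv d'\beta,\qquad d\alpha'\equiv d'\beta'\pmod j.
\]
By symmetry we may assume that $\alpha'$ or $\beta'$ exceeds $y$. Summing the reciprocal of that variable under the second congruence gives at most $B^{1+o(1)}/j$. One of $d,\alpha$ also exceeds $y$, and the first congruence gives another such factor. Each remaining variable contributes at most $B^{1+o(1)}$. Thus $\Lambda^2\E\ell(\ell-1)\le B^{O(1)}/j^2$, and the sum of this over $j>\sqrt J$ is $o(1)$.

Put $V_q=\E\nu(s)^q=B^{-(1-2^{-q})+o(1)}$. Apply (\ref{sieve}) to the sum over $b$, and then to the sum over $c$. The expected sum of the $q$-th powers of the terms is
\[
\Lambda^qV_q^3\sum_{j\text{-triples}}\frac{(w(a)w(b)w(c))^q}{ab}\ll\Lambda^q|\cA|V_q^6\frac{\fS(j)}T=B^{\,2q-5+6\cdot2^{-q}+o(1)}\frac{\fS(j)}T.
\]
The exponent $2q-5+6\cdot2^{-q}$ vanishes at $q=1$, where its derivative is $2-3\log2<0$. It is therefore negative for some $q\in(1,2)$, which proves (\ref{small}).

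\emph{Step 3: testing against functions of one vertex.} Put $\sigma_j=\fS(j)/J$. We show that, for all real functions $U,U'$ bounded by one,
\begin{equation}\label{test}
\big|\E\,U(X_i)U'(X_k)D_{ik}\big|\ll\eta\sigma_j.
\end{equation}
Write $s=X_i$ and $s'=X_k$. Let $\bar K^r$ be (\ref{model}) with $\nu(X_e)$ replaced by its mean $V$. For given $A$ and $c$, the variable $b$ ranges over an interval of length
\[
L_c=\max\{\eta A-jc,0\}=\eta A\,(1-j/J+O(\eta)).
\]
When $w(c)>0$, the sieve product for $w(b)w(b+jc)$ is $(1+o(1))\fS(j)(V_0V)^2$. Dropping the coprimality condition and using (\ref{sieve}) and (\ref{meanw}), we get
\begin{equation}\label{upper}
\E\bar K^r\le\Lambda V^3\sum_A\frac1{A^2}\sum_cw(c)\sum_bw(b)w(b+jc)=\kappa_j+O(\eta\sigma_j).
\end{equation}

On $\cG$, the conditional expectation $\E[\bar K^r\mid\cF_r]$ is the average, over $b_0\mid s_0$ and $a_0\mid s_0'$, of
\[
\Lambda V\sum_A\sum_cw(c)\sum_{a_1,b_1}\frac1{a_1b_1}.
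\]
Here $a_1,b_1$ have no prime factor $\le z$, and $(a_0a_1,b_0b_1,c)$ is a $j$-triple. For a lower bound, keep only the $c$ coprime to $a_0b_0$. This changes (\ref{meanw}) by a factor $1+o(1)$.

The solutions of $a_0a_1-b_0b_1=jc$ have the form $a_1=a^*+b_0t$, $b_1=b^*+a_0t$, with $t$ in an interval of length $L_c/(a_0b_0)$. A prime $p\le z$ excludes one class of $t$ if $p\mid jca_0b_0$, and two classes otherwise. The sieve product is therefore $(1+o(1))\fS(j)V_0^2V^4$. The condition $(a_1,c)=1$ excludes one further class for each of at most $3M$ primes above $z$, which is negligible. Since $1/(a_1b_1)=(1+O(\eta))a_0b_0/A^2$, estimate (\ref{sieve}) gives
\[
\E[\bar K^r\mid\cF_r]\ge\kappa_j-O(\eta\sigma_j)\quad\text{on }\cG.
\]
Now $\bar K^r\ge0$ and $\Pp(\cG)=1-O(\eta)$. Together with (\ref{upper}), this yields
\begin{equation}\label{condK}
\E\big|\E[\bar K^r\mid\cF_r]-\kappa_j\big|\ll\eta\sigma_j.
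\end{equation}

Next fix $b$ and apply (\ref{sieve}) to the sum of $w(c)w(b+jc)$ over $c$. We obtain
\[
\E[\bar K^r\mid s]\ll\frac{\sigma_j}{|\cA|}\sum_AD_A(s)\ll\sigma_j\,\tau(s_1)\sum_{b_0\mid s_0}\nu(b_0)\nu(s_0/b_0).
\]
The last sum is multiplicative in $s_0$, equals one at primes, and is at most $\tau(s_0)$. Its second moment is thus bounded, so $\|\E[\bar K^r\mid s]\|_2\le C_M\sigma_j$. The same bound holds with $s'$ in place of $s$.

Put $U_r=\E[U(s)\mid\cF_r]$ and $U_r'=\E[U'(s')\mid\cF_r]$. These are functions of $s$ and of $s'$ respectively. As $\bar K^r$ is $\cF_{r+1}$-measurable,
\[
\E\,UU'(\bar K^r-\kappa_j)=\E\,U_{r+1}U'_{r+1}(\bar K^r-\kappa_j).
\]
Replacing $U_{r+1}U_{r+1}'$ by $U_rU_r'$ costs at most
\[
C_M\sigma_j\big(\|U_{r+1}-U_r\|_2+\|U'_{r+1}-U'_r\|_2\big),
\]
and what remains is $O(\eta\sigma_j)$ by (\ref{condK}). Since $\sum_r\|U_{r+1}-U_r\|_2^2\le1$, and likewise for $U'$, the average cost over $r$ is at most $C_M\sigma_jR^{-1/2}$. This proves (\ref{test}).

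\emph{Step 4: from tests to the cut norm.} The vectors that attain $\|D\|$ may depend on all the variables. Removing this dependence is a sampling problem of the type treated by Alon et al.\ (2003). We use symmetrization, as do Rudelson and Vershynin (2007).

For independent integrable random elements $Y_k$ of $\ell^1$, symmetrization and the contraction principle (Ledoux and Talagrand 1991, Theorem 4.12) give
\begin{equation}\label{contract}
\E\sup_{\|u\|_\infty\le1}\sum_k|\langle u,Y_k\rangle|\le\sup_{\|u\|_\infty\le1}\sum_k\E|\langle u,Y_k\rangle|+4\,\E\Big\|\Big(\sum_kY_k^2\Big)^{1/2}\Big\|_1,
\end{equation}
where squares are taken coordinatewise. Indeed, they bound the excess by $4\E\|\sum_k\epsilon_kY_k\|_1$ for independent random signs $\epsilon_k$, and Cauchy--Schwarz applies in each coordinate.

The diagonal of $D$ vanishes. So $\|D\|$ is at most four times the average, over all sets $I$ of vertices, of the norm of the submatrix with rows $i\in I$ and columns $k\notin I$. Fix $I$ and restrict $D$ in this way. Let $\bar D_{ik}=\E[D_{ik}\mid X_i,X_k]$. For $D'=\bar D$ or $D'=D-\bar D$, Hölder's inequality and (\ref{small}) give
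\begin{equation}\label{rows}
\E\sum_i\Big(\sum_kD_{ik}'^2\Big)^{1/2}\le T^{1-1/q}\Big(\sum_{i,k}\E|D'_{ik}|^q\Big)^{1/q}=o(T).
\end{equation}
The same holds with rows and columns exchanged.

Given the vertex variables, the entries of $D-\bar D$ are independent and centered. Apply (\ref{contract}) to its columns and symmetrize within each column. By (\ref{rows}), $\E\|D-\bar D\|=o(T)$.

Given the row variables, the columns of $\bar D$ are independent. By (\ref{contract}) and (\ref{rows}),
\begin{align*}
\E\|\bar D\|&\le\E\sup_u\sum_k\E_{X_k}\Big|\sum_iu_i\bar D_{ik}\Big|+o(T)\\
&=\E\sup_{(U'_k)}\sum_i\Big|\sum_k\E_{X_k}U'_k(X_k)\bar D_{ik}\Big|+o(T),
\end{align*}
where the $U'_k$ range over functions bounded by one. Apply (\ref{contract}) once more, to the independent vectors $Y_i=\big(\Pp(X_k=t)\,\bar D_{ik}(X_i,t)\big)_{k,t}$. The error is the column form of (\ref{rows}). Hence
\[
\E\|\bar D\|\le\sup_{(U_i),(U'_k)}\sum_{i,k}\E\,U_i(X_i)U'_k(X_k)\bar D_{ik}+o(T).
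\]
By (\ref{test}) and $\sum_{j<J}\sigma_j\ll1$, the right side is $O(\eta T)$.
\end{proof}

\end{document}
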